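# The topological expansion of the HCIZ integral at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the complete $1/N^2$ expansion of the Harish-Chandra–Itzykson–Zuber integral at every real coupling, for broad classes of Hermitian spectra. The expansion holds in a complex neighbourhood of the coupling interval that is free of zeros and independent of $N$. Its coefficients are the analytic continuations of the perturbative series, and its planar term is given by an explicit rational curve. For arbitrary spectra we find the optimal range of real couplings. For regular spectral measures we show that the free energy has a phase transition exactly when the two measures have a gap at the same quantile.

## 1. Background and results

Let $A,B$ be Hermitian $N\times N$ matrices with eigenvalues $a_1\le\dots\le a_N$, $b_1\le\dots\le b_N$ and empirical measures $\mu_A,\mu_B$. Put
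$$I_N(t)=\int_{U(N)}e^{Nt\operatorname{Tr}AUBU^*}\,dU .$$
After affine changes of $A$ and $B$, we may assume that both spectra lie in $[0,1]$ and that real couplings are nonnegative.

### Previous results

*Formal series.* Following Itzykson and Zuber [IZ], Zinn-Justin [ZJ] studied the planar free energy as a formal series in the moments. He related it to the dispersionless Toda hierarchy and to a rational curve. Goulden, Guay-Paquet and Novak [GGN] proved that for $d\le N$,
$$[t^d]\log I_N=\sum_{g\ge0}N^{2-2g}\,[t^d]F_g(t;\mu_A,\mu_B).\tag{1}$$
The coefficients of $F_g$ are universal polynomials in the moments, given by genus $g$ monotone double Hurwitz numbers.

*Small coupling.* For small real $t$, these series give the true asymptotics, at leading order by [CGM] and at all orders by Guionnet and Novak [GN]. Novak [N] extended this to complex parameters, for $|t|$ below an unspecified constant $\varepsilon<2/27$.

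*Arbitrary coupling.* Guionnet and Zeitouni [GZ] proved that $F(t;\mu,\nu)=\lim N^{-2}\log I_N(t)$ exists for real $t$ when $\mu_A\to\mu$ and $\mu_B\to\nu$, and established Matytsin's variational formula [M]. Maillard and Mourrat [MM] list the few solved cases and give a convergent numerical scheme. Huang [H] controls subleading terms in the drift of a weighted model of nonintersecting bridges, assuming that Matytsin's solution extends past its final time and is noncritical. A phase transition for two-point spectra is analysed in [DKV, DK]. A link between spectral gaps and phase transitions is suggested among the open problems of [G].

To my knowledge, for general spectra beyond small coupling, neither the expansion nor the analyticity of $F$ was known.

### New results

Set $a_i=0$ for $i\le0$ and $a_i=1$ for $i>N$, and likewise for $b$. Let $\alpha_i=a_{i+1}-a_i$ and $\beta_j=b_{j+1}-b_j$ be the gaps. Define
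$$w_A(\delta)=\max_i\,(a_{i+\lceil\delta N\rceil}-a_i),\qquad \Gamma(A,B)=N\max_q\sum_{i,j=0}^N\alpha_i\beta_jq_{ij}.$$
The second maximum is over *admissible* $q$: row and column sums are at most $1$, and $0\le q_{ij}\le1/(1+|i-j|)$. Below, $c_0>0$ is a small absolute constant.

**Theorem 1.** Let $T>0$, and let $\mathcal C$ be a family of pairs $(A,B)$ of any sizes. Assume one of the following.

* (a) $T<1$, with no condition on the spectra.
* (b) For some $\delta\in(0,1/4)$, we have $T\,w_A(\delta)w_B(\delta)\log(1/\delta)\le c_0\delta$ on $\mathcal C$.
* (c) $\Gamma$ is bounded on $\mathcal C$.

Then there are $C$, $N_0$ and a convex complex neighbourhood $\Omega$ of $[0,T]$ such that the following hold for all pairs in $\mathcal C$ of size $N\ge N_0$.

1. $I_N$ has no zeros in $\Omega$.
2. Every $F_g(t;\mu_A,\mu_B)$ continues analytically to $\Omega$, with $|F_g|\le C^{g+1}(2g)!$. For all $G\ge1$ and $t\in\Omega$,
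$$\Big|\log I_N(t)-\sum_{g<G}N^{2-2g}F_g(t;\mu_A,\mu_B)\Big|\le N^2\,(CG/N)^{2G}.$$
3. Suppose the spectra are simple and $0<t\le T$. There are real numbers $u_1<\dots<u_N<v_N<\dots<v_1$ and $r_i,\tilde r_j>0$ such that
$$X(w)=\frac1N\sum_j\frac{\tilde r_j}{v_j-w},\qquad Y(w)=\frac1N\sum_i\frac{r_i}{w-u_i}\tag{2}$$
satisfy
$$r_iX'(u_i)=1=-\tilde r_jY'(v_j),\qquad X(u_i)=a_i+\mathrm{const},\qquad Y(v_j)=tb_j+\mathrm{const}.$$
These equations determine $\pi^*_{ij}=r_i\tilde r_j/(v_j-u_i)^2$ uniquely, and
$$(tF_0')'=N^{-2}\sum_{i,j}a_ib_j\pi^*_{ij}.$$

The theorem applies for **every** $T$ in the following two situations.

* The spectra converge weakly, together with their extreme eigenvalues, to measures whose quantile functions have Hölder exponents with sum greater than $1$. This is (b), and no local spacing assumption is needed. The semicircle and atomless Marchenko–Pastur laws have exponent $2/3$.
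* $A$ is arbitrary and all gaps of $B$ are $O(1/N)$. This is (c).

Suppose $\mu_A\to\mu$ and $\mu_B\to\nu$ within $\mathcal C$. By Vitali's theorem, $F(t;\mu,\nu)$ is then the analytic continuation of the planar series along $[0,T]$. Expanding $I_N(t+\xi/N)/I_N(t)$ also gives a central limit theorem. Under the tilted Haar measure, $\operatorname{Tr}AUBU^*-NF_0'(t;\mu_A,\mu_B)$ converges to a centred Gaussian of variance $F''(t;\mu,\nu)$.

Call $\mu$ *regular* if its support is a finite union of compact intervals, its density $f$ is continuous and positive in their interiors, and $\int_{\operatorname{supp}\mu}dx/f<\infty$. Square-root edges are allowed. A *gap level* of $\mu$ is a value $\mu((-\infty,x])\in(0,1)$ with $x\notin\operatorname{supp}\mu$.

**Theorem 2.**

1. The constant $1$ in (a) is optimal. For rank-one projections, the zeros of $I_N$ accumulate at $t=1$.
2. For regular $\mu,\nu$, the function $F(t;\mu,\nu)$ is real analytic on $(0,\infty)$ if and only if $\mu$ and $\nu$ have no common gap level.

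We do not treat critical couplings, the expansion beyond a transition, or complex spectra.

**Method.** Ratios of HCIZ integrals satisfy an exact differential system with small parameter $1/N$, of Jimbo–Miwa–Môri–Sato type [JMMS]. Cauchy matrices are uniformly hyperbolic equilibria of this system. The main step is to show that the true solution stays near one of them. For this we read a Toda-type bilinear identity as an elliptic equation on the set of spectra, and adapt the idea behind the Evans–Krylov theorem: second differences of a solution of a convex elliptic equation are superharmonic. Perron's method for slow manifolds then gives the expansion.

## 2. Exact identities

A *configuration* $\omega=(A,B)$ is a pair of multisets of $n$ points of $[0,1]$. For $e=(x,y)$, the configuration $\omega\pm e$ has $x$ inserted in or deleted from $A$, and $y$ likewise in $B$. We write $e\in\omega$ for any of the $n^2$ pairs $(a_i,b_j)$.

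For $s>0$ put $\theta=s\partial_s$. By the HCIZ formula,
$$\tau(\omega):=\frac{\det(e^{sa_ib_j})}{\Delta(A)\Delta(B)}=\frac{s^{n(n-1)/2}}{\prod_{k<n}k!}\,I_n(s/n),$$
where $\Delta$ is the Vandermonde determinant. So $\tau$ is positive and analytic, and identities need only be checked for distinct points. Define
$$K^\pm_\omega(e)=\frac{\tau(\omega\pm e)}{\tau(\omega)},\qquad p_\omega=\frac{K^+_\omega K^-_\omega}{s},\qquad m_\omega(e,e')=\frac{\tau(\omega+e+e')\,\tau(\omega)}{\tau(\omega+e)\,\tau(\omega+e')},$$
where $K^-_\omega$ and $p_\omega$ require $e\in\omega$. The *cross ratios* of a positive kernel $K$ are
$$K[e,e']=\frac{K(x,y)K(x',y')}{K(x,y')K(x',y)}.$$
Write $R_\omega(e,e')=K^+_\omega[e,e']$.

The Desnanot–Jacobi identity says
$$(x-x')(y-y')\,m_\omega(e,e')=1-1/R_\omega(e,e').\tag{3}$$
Letting $e'\to e$ gives
$$\rho_\omega(e):=\partial_x\partial_y\log K^+_\omega(e)=s\,p_{\omega+e}(e)>0,\qquad \log R_\omega(e,e')=\int_x^{x'}\!\!\int_y^{y'}\rho_\omega.\tag{4}$$
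From the definitions, $K^-_\omega[e,e']=R_{\omega-e-e'}(e,e')$ when $e,e'$ use different rows and columns.

By (4), $\partial_{a_i}\partial_{b_j}\log\tau=sp_{ij}$, where $p_{ij}=p_\omega(a_i,b_j)$. Differentiating $\sum_j\partial_{b_j}\log\tau=s\sum_ia_i$ and its mirror image shows that **$p_\omega$ is doubly stochastic**. Homogeneity gives
$$\theta^2\log\tau=s\sum_{i,j} a_ib_jp_{ij}.\tag{5}$$

For $i\le j$, $i'\ge i$ and $j'\le j$, positivity of $\rho$ gives $p_{ij}p_{i'j'}\le p_{ij'}p_{i'j}$. Sum over these $i',j'$, whose total $p$-mass is at least $j-i+1$. With the symmetric case, this gives
$$p_{ij}\le1/(1+|i-j|).\tag{6}$$

**Lemma 3.** For $e=(x,y)$,
$$\theta\log K^+_\omega(e)=sxy+\sum_{e'\in\omega}\frac{p_\omega(e')}{K^+_\omega[e,e']},\qquad \theta\log K^-_\omega(e)=1-sxy-\sum_{e'\in\omega}\frac{p_\omega(e')}{K^-_\omega[e,e']}.\tag{7}$$

*Proof.* Regard $A,B$ as diagonal matrices with characteristic polynomials $P_A,P_B$. Let $E=(e^{sa_ib_j})$ and $H=E^{-1}$. Let $\xi$ be the row $(e^{sxb_j})_j$ and $\zeta$ the column $(e^{sa_iy})_i$. The Schur complement formula and Cramer's rule give
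$$S:=e^{sxy}-\xi H\zeta=K^+(x,y)P_A(x)P_B(y),\qquad H_{ji}P_A'(a_i)P_B'(b_j)=K^-(a_i,b_j).$$
We have $\partial_xS(a_i,y)=s(y\zeta-EBH\zeta)_i$ and $\partial_yS(x,b_j)=s(x\xi-\xi HAE)_j$. Since $\partial_sE=AEB$, multiplying out yields
$$\partial_sS=xyS+s^{-2}\sum_{i,j}\partial_yS(x,b_j)\,H_{ji}\,\partial_xS(a_i,y).$$
This is the first formula. The matrix $Z=(s^{-1}\partial_x\partial_yS(a_i,b_j))$ equals $E+sAEB-sEBHAE$. Hence $\theta H=H-sBHA-HZH$. Since $Z_{ij}H_{ji}=p_{ij}$, this is the second formula. ∎

We use three standard facts about rescaling the rows and columns of a positive matrix.

* **(S1)** There is a unique doubly stochastic rescaling, and it depends continuously on the cross ratios (Sinkhorn).
* **(S2)** If an $n\times n$ doubly stochastic $p$ has cross ratios in $[1/M,M]$, then $1/M\le np_{ij}\le M$. To see this, sum $p_{ij}p_{i'j'}\le Mp_{ij'}p_{i'j}$ and the reverse bound over $i',j'$.
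* **(S3)** Suppose two matrices have entries bounded above and below, row and column means $1+O(\varepsilon)$, and cross ratios equal up to $O(\varepsilon)$. Then their entries agree up to $O(\varepsilon)$. This follows from Birkhoff's contraction theorem applied to the scaling factors.

## 3. A priori bounds

**Proposition 4.** Under (a), (b) or (c), there are $T_1>T$ and $M$ with the following property. For each $L$ and all sufficiently large $N$, if $\eta$ arises from a size $N$ member $\omega$ of $\mathcal C$ by at most $L$ insertions or deletions of pairs, then
$$\iint_{[0,1]^2}\rho_\eta\le M\qquad(0<s\le T_1N).$$

It matters that $M$ does not depend on $L$.

*Proof.* Let $a_i,b_j$ denote the points of $\eta$, and $n$ its size. For a rectangle $J$ put $R_J=\exp\iint_J\rho_\eta$, which tends to $1$ as $s\to0$. By (7),
$$\theta\log R_J=s|J|+\sum_{e'\in\eta}p_\eta(e')\,(r_1+r_2-r_3-r_4).$$
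Here the $r_k$ are the values of $1/R_\eta(\cdot,e')$ at the corners of $J$, with $r_1,r_2$ at the lower left and upper right.

If $e'\in J$, then $r_1,r_2\le1\le r_3,r_4$. Put $P=r_3r_4$, so that $r_1r_2=P/R_J$ and $1\le P\le R_J$. Then
$$r_1+r_2-r_3-r_4\le1+P/R_J-2\sqrt P\le1/R_J-1.\tag{8}$$

**(a)** For $J=[0,1]^2$ we obtain $\theta\log R_J\le s-n(1-1/R_J)$. Hence $R_J\le(1-s/n)^{-1}$ for $s<n$, and any $T_1\in(T,1)$ works.

**(b)** Take $T_1=2T$ and $d=\lceil\delta N\rceil\ge L$. Any $d$ consecutive gaps of $\eta$ have total length at most $2w_A$, respectively $2w_B$. By (4) and (6), $\rho_\eta\le s/(1+|i-j|)$ on the cell $(a_i,a_{i+1})\times(b_j,b_{j+1})$.

Fix an integer $k$ with $0\le kd\le n$. Choose integers $i_1\in((k-2)d,(k-1)d]$ and $i_2\in[(k+1)d,(k+2)d)$ uniformly at random. Let $J$ be the union of the cells with $i,j\in[i_1,i_2)$. Let $J'$ be the union of the cells with exactly one index in that range.

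A cell lies in $J'$ with probability at most $\min(1,2|i-j|/d)$, and only if one of its indices is within $2d$ of $kd$. So the expected integral over $J'$ of our bound on $\rho_\eta$ is at most $CT_1w_Aw_B\log(1/\delta)/\delta$. For small $c_0$ we can therefore fix $i_1,i_2$ such that $\iint_{J'}\rho_\eta\le0.01$ for all $s\le T_1N$.

For any $e'$, let $e''$ be the nearest point of $J$. By (4), at each corner $c$ of $J$,
$$|\log R_\eta(c,e')-\log R_\eta(c,e'')-\log R_\eta(e'',e')|\le0.01.$$
When $R_J\ge2$, inequality (8) at $e''$ therefore gives $r_1+r_2-r_3-r_4\le-1/(4R_\eta(e'',e'))$ at $e'$. On the at least $d-1$ rows meeting $J$, we have $R_\eta(e'',e')=1$. So, for small $c_0$,
$$\theta\log R_J\le64\,s\,w_Aw_B-(d-1)/4<0\qquad\text{whenever }R_J\ge2.$$
Thus $R_J\le2$. These $O(1/\delta)$ rectangles cover all cells with $|i-j|\le d$. On the other cells $\rho_\eta\le T_1/\delta$.

**(c)** Take $T_1=2T$. Let $\alpha'_k,\beta'_l$ be the gaps of $\eta$. For $\lambda,\kappa\in[0,1]$, let $\eta_{\lambda\kappa}$ have points $a_k+\lambda\alpha'_k$ and $b_l+\kappa\beta'_l$, where $0\le k,l\le n$. This family interpolates between the four configurations obtained by adding a corner of $[0,1]^2$ to $\eta$. Hence
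$$\iint\rho_\eta=s\int_0^1\!\!\int_0^1\sum_{k,l}\alpha'_k\beta'_l\,p_{kl}(\eta_{\lambda\kappa})\,d\lambda\,d\kappa.$$
Let $f_{ik}$ be the fraction of the $i$th $A$-gap of $\omega$ that lies in the $k$th $A$-gap of $\eta$, or $0$ if the former is empty. Define $\tilde f$ likewise for $B$. The integrand equals $\sum\alpha_i\beta_jq_{ij}$ with $q=fp\tilde f^T$.

Since $f$ and $\tilde f$ vanish more than $L$ away from the diagonal, (6) shows that $q/C_L$ is admissible. This gives a bound depending on $L$. The argument applies to any configuration whose counting functions are within $L+3$ of those of $\omega$. It therefore bounds the cross ratios of $K^\pm_{\eta_{\lambda\kappa}}$, and (S2) gives $p(\eta_{\lambda\kappa})\le C'_L/N$.

All but $L$ column sums of $f$ are at most $1$, and the others are at most $L+1$. The same holds for $\tilde f$. So the row and column sums of $q$ are at most $1+O_L(1/N)$. Also $q_{ij}\le2/(1+|i-j|)$ for large $N$: use (6) if $|i-j|\ge4L$, and $p\le C_L'/N$ otherwise. Thus $q/2$ is admissible, and $M=2T_1\sup\Gamma$ works. ∎

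From now on, constants depend only on $T$ and $\mathcal C$ unless stated otherwise. Apply Proposition 4 with a slightly larger $L$. Then (S2), (3) and (4) give
$$Np_\eta\asymp1,\qquad \rho_\eta\asymp m_\eta\asymp s/N,\qquad |\log K^\pm_\eta[e,e']|\le C|x-x'||y-y'|.\tag{9}$$
Cross ratios are multiplicative under subdivision of rectangles. So they are uniformly Lipschitz in all four variables.

## 4. The differential system and its equilibria

In this section $\langle\cdot\rangle$ denotes an average over indices, and matrix products carry a factor $1/N$. The norm $\|\cdot\|$ is the largest absolute value of an entry. Quotients, functions of matrices, and products with $\pi$, $V$ or $V^\pm$ are entrywise; $\circ$ also denotes the entrywise product. A *gauge* matrix has the form $f_i+g_j$. Let $\Pi$ be the projection that kills gauge matrices and has as its range the space $\mathfrak B$ of matrices with zero row and column means.

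For $z=(\pi,\phi)\in(1+\mathfrak B)\times\mathfrak B$, where $1$ is the all-ones matrix, set
$$k^\pm=\sqrt\pi\circ e^{\pm\phi},\qquad V^\pm=\frac{k^\pm(k^\mp)^Tk^\pm}{k^\pm},$$
$$\mathcal F_t(z)=\Big(\pi(V^+-V^-),\ \Pi\big(t\,a\otimes b+\tfrac12(V^++V^-)\big)\Big).$$
This vector field takes values in $\mathfrak B^2$. Near real states with $\log\pi$ and $\phi$ bounded, it is holomorphic and bounded on complex balls of radius independent of $N$.

The *true state* at $s=Nt$ is $\pi=Np_\omega$, $\phi=\frac12\Pi\log(K^+_\omega/K^-_\omega)$. Its $k^\pm$ have the cross ratios of $K^\pm_\omega$, so (7) becomes
$$N^{-1}\theta z=\mathcal F_t(z).\tag{10}$$

A *Cauchy kernel* is a matrix $k_{ij}=\sqrt{r_i\tilde r_j}/(v_j-u_i)$, with $u,v$ ordered as in Theorem 1, such that $\pi=k\circ k$ has row and column means $1$. We identify it with the state $(\pi,0)$. There $V^+=V^-=V[k]:=(V(u_i,v_j))$, where
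$$V(\lambda,\kappa)=\Big\langle\pi_{ij}\frac{(\kappa-\lambda)(v_j-u_i)}{(v_j-\lambda)(\kappa-u_i)}\Big\rangle.\tag{11}$$
Let $X,Y$ be as in (2). Substituting $\kappa-\lambda=(v_j-\lambda)-(v_j-u_i)+(\kappa-u_i)$ gives
$$V(\lambda,\kappa)=(\text{function of }\lambda)+(\text{function of }\kappa)-X(\lambda)Y(\kappa).\tag{12}$$
So $k$ is an *equilibrium*, meaning a zero of $\mathcal F_t$, exactly when $\Pi(X(u)\otimes Y(v))=\Pi(t\,a\otimes b)$. After a rescaling $(r,\tilde r)\to(cr,\tilde r/c)$, these are the equations of Theorem 1(3).

Consider the real curve $w\mapsto(X(w),Y(w))$. Its arc over $(u_i,u_{i+1})$ is a graph over the whole $Y$-axis, with $X$ between $X(u_i)$ and $X(u_{i+1})$. Call it *vertical*. Its arc over $(v_{j+1},v_j)$ is a graph over the whole $X$-axis, with $Y$ between $Y(v_j)$ and $Y(v_{j+1})$. Call it *horizontal*. By the intermediate value theorem, every vertical arc meets every horizontal arc, even if the arcs come from different kernels.

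**Lemma 5 (uniqueness).** For simple spectra and $t>0$, at most one Cauchy kernel is an equilibrium.

*Proof.* Take two, and translate their curves so that $X(u_i)=a_i$ and $Y(v_j)=tb_j$. Each parametrization is birational, since $(a_i,\infty)$ has one preimage and it is a simple pole of $Y$. So each curve is irreducible of bidegree $(N,N)$ in $\mathbb P^1\times\mathbb P^1$.

At $(a_i,\infty)$ both curves have tangent $1/Y=N(X-a_i)$. At $(\infty,tb_j)$ both have tangent $1/X=N(Y-tb_j)$. The vertical arcs of each meet the horizontal arcs of the other. The total intersection multiplicity is thus at least $4N+2(N-1)^2>2N^2$. By Bézout's theorem the curves coincide. The parametrizations then differ by a Möbius map, so the kernels have the same cross ratios. Now use (S1). ∎

This resembles the rigidity of genus zero Harnack curves [KO].

**Lemma 6 (hyperbolicity).** Let $k$ be a Cauchy kernel with $1/M\le k\le M$, and let $\mathcal A$ be the derivative of $\mathcal F_t$ at $k$. Then $\|(i\xi-\mathcal A)^{-1}\|\le C(M)$ for all real $\xi$, in the operator norm induced by $\|\cdot\|$.

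*Proof.* Put $W=k_{ij}k_{ij'}k_{i'j}k_{i'j'}$ and
$$(Q_\pm h)_{ij}=\pi_{ij}^{-1}\big\langle W\,(h_{ij}-h_{ij'}-h_{i'j}\pm h_{i'j'})\big\rangle_{i',j'}.$$
Let $\mathcal H$ be the orthogonal complement of the gauge matrices in $L^2(\pi)$, with projection $P$. Write a variation as $\delta\pi=2\pi h$, $\delta\phi=\Pi\psi$, with $h,\psi\in\mathcal H$. Differentiation gives
$$\mathcal A(h,\psi)=(-Q_+\psi,\,-PQ_-h).$$
Both $Q_\pm$ are bounded and self-adjoint on $L^2(\pi)$. The quadratic form of $Q_+$ is $\frac14\langle W|h_{ij}-h_{ij'}-h_{i'j}+h_{i'j'}|^2\rangle$. So $Q_+$ kills gauge matrices, maps into $\mathcal H$, and satisfies $c\le Q_+\le C$ on $\mathcal H$.

*Eigenvectors.* For each of the $(N-1)^2$ pairs of arcs, choose a node: $\lambda\in(u_i,u_{i+1})$ and $\kappa\in(v_{j+1},v_j)$ with $X(\lambda)=X(\kappa)$ and $Y(\lambda)=Y(\kappa)$. Put $\Lambda=V(\lambda,\kappa)$.

The fraction in (11) is a cross ratio of $1/(v-u)$ on $[u_1,u_N]\times[v_N,v_1]$. Such cross ratios are extremal at the corners, so $\Lambda\ge M^{-4}$. By (12) and $V(w,w)=0$, we have $V(\kappa,\lambda)=-\Lambda$.

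Define vectors $\mathsf e_w=(\sqrt{r_i}/(w-u_i))_i$ and $\mathsf f_w=(\sqrt{\tilde r_j}/(v_j-w))_j$. Partial fractions and (11) give, entrywise,
$$k\mathsf f_w=(X(w)-X(u))\mathsf e_w,\qquad k^T\mathsf e_w=(Y(w)-Y(v))\mathsf f_w,$$
$$kk^T\mathsf e_w=V(u,w)\mathsf e_w,\qquad k^Tk\mathsf f_w=V(w,v)\mathsf f_w.$$
For any matrix $Z$ we have $Q_\pm(Z/k)=(\mathcal DZ\pm\mathcal BZ)/k$, where
$$\mathcal DZ=VZ-kk^TZ-Zk^Tk,\qquad \mathcal BZ=kZ^Tk.$$
Take $Z=\mathsf e_\lambda\otimes\mathsf f_\kappa$, $Z'=\mathsf e_\kappa\otimes\mathsf f_\lambda$ and $S_{ij}=(X(u_i)-X(\lambda))(Y(v_j)-Y(\lambda))$. Using (12),
$$\mathcal DZ=\Lambda Z-S\circ Z,\quad \mathcal DZ'=-\Lambda Z'-S\circ Z',\quad \mathcal BZ=S\circ Z',\quad \mathcal BZ'=S\circ Z.$$
Thus $h_\pm=(Z\pm Z')/k$ satisfy $Q_\pm h_\pm=\Lambda h_\mp$. Hence $h_-\in\mathcal H$ and $Q_+PQ_-h_-=\Lambda^2h_-$.

*Completeness.* We have
$$\langle\mathsf e_w\mathsf e_{w'}\rangle=-\frac{Y(w)-Y(w')}{w-w'},\qquad \langle\mathsf f_w\mathsf f_{w'}\rangle=\frac{X(w)-X(w')}{w-w'}.$$
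For two different nodes these formulas give $\langle Z_1\circ Z_2\rangle=\langle Z_1'\circ Z_2'\rangle$ and $\langle Z_1\circ Z_2'\rangle=\langle Z_1'\circ Z_2\rangle$. So $h_-$ of one node is orthogonal to $h_+$ of the other.

For a single node the inner product is $\langle\mathsf e_\lambda^2\rangle\langle\mathsf f_\kappa^2\rangle-\langle\mathsf e_\kappa^2\rangle\langle\mathsf f_\lambda^2\rangle$. We show that it is positive. The map $\chi(w)=(\lambda-w)/(\kappa-w)$ sends $[u_1,u_N]$ onto some $[-c_1,c_2]$ with $c_1,c_2>0$, and sends every $v_j$ outside this interval. Use $\langle\mathsf e_\lambda\mathsf e_\kappa\rangle=\langle\mathsf f_\lambda\mathsf f_\kappa\rangle=0$.

* With weights proportional to $\mathsf e_\kappa^2$, the variable $\mathsf e_\lambda/\mathsf e_\kappa=1/\chi(u)$ has mean zero and avoids $(-1/c_1,1/c_2)$. Its second moment is therefore at least $1/(c_1c_2)$.
* With weights proportional to $\mathsf f_\lambda^2$, the variable $\mathsf f_\kappa/\mathsf f_\lambda=\chi(v)$ has mean zero and avoids $[-c_1,c_2]$. Its second moment therefore exceeds $c_1c_2$.

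Multiplying the two bounds proves positivity. So the $h_-$ are independent. They form a basis of $\mathcal H$, whose dimension is $(N-1)^2$. It follows that $Q_+^{1/2}PQ_-Q_+^{1/2}\ge M^{-8}$, and hence $PQ_-\ge c$ on $\mathcal H$.

*The resolvent.* Since $\mathcal A$ is bounded, we may assume $|\xi|\le C$. Suppose
$$i\xi h+Q_+\psi=f,\qquad i\xi\psi+Q_-h=g+\gamma,$$
with $h,\psi\in\mathcal H$, $\|f\|,\|g\|\le1$ and $\gamma$ a gauge matrix. Pair the first equation with $\psi$ and the second with $h$, and add real parts. This bounds $h$ and $\psi$ in $L^2$. Then $\gamma_{ij}=\gamma'_i+\gamma''_j$ with $\gamma',\gamma''$ bounded in $L^2$.

The terms containing $h_{i'j'}$ or $\psi_{i'j'}$ are now bounded entrywise. So $H=h\pm\psi$ satisfies
$$\pm i\xi H_{ij}+\pi_{ij}^{-1}\langle W(H_{ij}-H_{ij'}-H_{i'j})\rangle_{i',j'}=\gamma'_i+\gamma''_j+O(1).$$
Fix a row, multiply by $\pi_{ij}\overline{H_{ij}}$, average over $j$, and take real parts. The term $\gamma'_i$ drops out because $H\in\mathcal H$. The difference $H_{ij}-H_{ij'}$ contributes at least $c\langle|H_{ij}|^2\rangle_j$. The other terms contribute at most $C\langle|H_{ij}|^2\rangle_j^{1/2}$.

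So every row of $H$ is bounded in $L^2$, and likewise every column. Averaging the equation along rows and columns bounds $\gamma'$ and $\gamma''$ entrywise. Finally $(\pm i\xi+V_{ij})H_{ij}=O(1)$, with $V_{ij}\ge c$. ∎

**Lemma 7 (correction).** Let the spectra be simple and $t>0$. Let $k$ be a Cauchy kernel with $1/M\le k\le M$, and suppose $\varepsilon=\|\Pi(t\,a\otimes b+V[k])\|$ is small enough in terms of $M$. Then a Cauchy equilibrium $k^*$ exists, and $\|k-k^*\|\le C(M)\varepsilon$.

*Proof.* By Lemma 6 at $\xi=0$, the map $\Phi(\pi)=-\Pi V^+(\pi,0)$ has a Lipschitz local inverse on a ball of radius $c(M)$ about $\Phi(k\circ k)$. By (12), $\Phi$ sends Cauchy kernels into
$$\mathcal R=\{\Pi(a'\otimes b'): a',b'\text{ strictly increasing}\},$$
a manifold of dimension $2N-3$.

Write $\Phi(k\circ k)$ and $\Pi(t\,a\otimes b)$ in this form, with first factors running from $0$ to $1$ and second factors of mean zero. The second factors then differ by at most $2\varepsilon$. Interpolating both factors linearly gives a path in $\mathcal R$ of diameter $O(\varepsilon)$. Lift it by $\Phi^{-1}$. We show that the set of times at which the lift is Cauchy is open and closed.

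By a Möbius map, normalize $u_1=-1$, $u_N=0$, $v_1=1$. By (S1), the remaining $2N-3$ points parametrize Cauchy kernels continuously and injectively. Openness follows from invariance of domain.

Along a convergent sequence of lifted Cauchy kernels, the cross ratio $(1+v_N)/(2v_N)$ stays bounded, so $v_N$ stays away from $0$. If two $u$'s or two $v$'s collided, two rows or columns of $\Phi$ would coincide in the limit. This is impossible in $\mathcal R$, which proves closedness. ∎

## 5. The true state is close to the equilibrium

**Proposition 8.** Fix $T_2<T_1$. For large $N$, every $\omega\in\mathcal C$ of size $N$ with simple spectra, and every $0<t\le T_2$, the Cauchy equilibrium $z^*(t)=(\pi^*,0)$ exists and $\pi^*\asymp1$. Moreover $\|z(t)-z^*(t)\|\to0$ uniformly as $N\to\infty$.

*Proof.* Fix a small $\varepsilon>0$, then a large $L$, and then let $N\to\infty$. Constants do not depend on $\varepsilon$ or $L$. We use the fast time $\sigma$ defined by $s=Nte^{\sigma/N}$, with $\sigma=0$ unless stated otherwise.

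**Step 1: a random walk on configurations.** Fix $e_0\in\omega$. Mark $\varepsilon$-dense subsets of $A$ and of $B$, of size $O(1/\varepsilon)$, containing the coordinates of $e_0$. A pair is *marked* if both its points are marked, and *free* if neither is.

Start at $\eta_0=\omega$. From $\eta$, of size $n$, draw $e'\in\eta$ with probability $p_\eta(e')/n$. If $e'$ is free, move to $\eta+e'$ or $\eta-e'$ with equal probability. Otherwise stay, which happens with probability $o(1)$. Let $\mathsf Lf(\eta)$ be the expected change of $f$ in one step. We run $L$ steps, so (9) holds throughout.

A *shift* $\mathsf v$ adds or removes at most two marked pairs with distinct coordinates, using a common sign, and changes $\sigma$ by $0$ or $\pm\varepsilon$. Put
$$\ell_{\mathsf v}(\eta)=\log\frac{\tau(\eta+\mathsf v)}{\tau(\eta)},\qquad D_{\mathsf v}(\eta)=\sum_{e'\text{ free}}\frac{p_\eta(e')}n\log^2\frac{p_{\eta+\mathsf v}(e')}{p_\eta(e')}.$$
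For free $e'$, the definition of $p$ gives
$$\ell_{\mathsf v}(\eta+e')+\ell_{\mathsf v}(\eta-e')-2\ell_{\mathsf v}(\eta)=\log\frac{p_{\eta+\mathsf v}(e')}{p_\eta(e')}+O(1/N).$$
Both $p_\eta/n$ and $p_{\eta+\mathsf v}/n$ give mass $1+o(1)$ to the free pairs. Also $w-1-\log w\asymp\log^2w$ on compact subsets of $(0,\infty)$. Hence
$$-CD_{\mathsf v}-o(1)\le\mathsf L\ell_{\mathsf v}\le-cD_{\mathsf v}+o(1).\tag{13}$$

The function $\ell_{\mathsf v}+\ell_{-\mathsf v}$ is within $C$ of a constant. Indeed, (9) controls second differences of $\log\tau$ in the pairs, (7) controls mixed differences in a pair and $\sigma$, and (5) controls second differences in $\sigma$. Summing (13) along the walk therefore gives
$$\sum_{j<L}\mathbb E D_{\mathsf v}(\eta_j)\le C.$$

Now let $\Xi$ be one of the following functions of $\eta$:

* $\log(m_\eta(e,e'')/t)$, for marked $e,e''$ with distinct coordinates;
* $\log(Np_\eta(e))$, for marked $e$, at $\sigma=0$ or $\sigma=\varepsilon$.

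Each is bounded, and is a constant plus a combination of at most three $\ell_{\mathsf v}$ with bounded coefficients. So (13) gives $\sum_{j<L}\mathbb E|\mathsf L\Xi(\eta_j)|\le C$. The conditional mean square increment of $\Xi$ is $\mathsf L(\Xi^2)-2\Xi\,\mathsf L\Xi$. Therefore
$$\sum_{j<L}\mathbb E\big(\Xi(\eta_{j+1})-\Xi(\eta_j)\big)^2\le C.$$

Choose $j<L$ uniformly, put $\eta=\eta_j$, and draw $e'=(x',y')$ from $p_\eta/n$. The number of shifts and of functions $\Xi$ is bounded in terms of $\varepsilon$. So for large $L$, with probability at least $1-\varepsilon$, the pair $e'$ is free and
$$\Big|\log\frac{p_{\eta+\mathsf v}(e')}{p_\eta(e')}\Big|\le\varepsilon^2,\qquad|\Xi(\eta+e')-\Xi(\eta)|\le\varepsilon^2\qquad\text{for all }\mathsf v,\Xi.\tag{14}$$
In Steps 2 and 3 we work on this event.

**Step 2: $K^+_\eta$ is nearly Cauchy.** By (14) and (3), $R_{\eta+e'}=R_\eta+O(\varepsilon^2)$ on marked rectangles. By Lipschitz continuity they agree up to $O(\varepsilon)$ on all rectangles with corners in $A\times B$. So $m_\eta(\cdot,e')=K^+_{\eta+e'}/K^+_\eta$ has cross ratios $1+O(\varepsilon)$ there.

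Put $G(x,y)=1-1/R_\eta((x,y),e')$. Choose $x_*\in A\setminus\{x'\}$ and $y_*\in B\setminus\{y'\}$. By (3),
$$G(a_i,b_j)=f_ig_j(1+O(\varepsilon)),\qquad f_i=G(a_i,y_*),\quad g_j=\frac{G(x_*,b_j)}{G(x_*,y_*)}.$$
By (4), $f$ and $g$ are strictly monotone in the same direction. Changing both signs if necessary, they increase.

Since $1-G\asymp1$, we have $1-f_ig_j\asymp1$. Up to rescaling rows and columns, $K^+_\eta(a_i,b_j)$ equals $(1+O(\varepsilon))/(1-f_ig_j)$. By bilinearity, $1-fg>0$ on $[f_1,f_N]\times[g_1,g_N]$. So $f_1,\dots,f_N,1/g_N,\dots,1/g_1$ are cyclically ordered on $\mathbb{RP}^1$. A Möbius map and (S1) now produce an $N\times N$ Cauchy kernel $k$ whose cross ratios are $R_\eta+O(\varepsilon)$. By (S2), $k\asymp1$.

**Step 3: $k$ is nearly an equilibrium.** The definitions give
$$\frac{m_\eta(e,e')}{m_{\eta-e-e'}(e,e')}=\frac{p_{\eta+e'}(e)}{p_\eta(e)}\cdot\frac{p_\eta(e')}{p_{\eta-e}(e')}.$$
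For marked $e$, (14) makes the right side $1+O(\varepsilon^2)$ at both $\sigma=0$ and $\sigma=\varepsilon$. By (3), the function
$$\psi_e(\sigma)=\log\big(K^+_\eta[e,e']/K^-_\eta[e,e']\big)$$
is $O(\varepsilon^2)$ at both times. Its second derivative is bounded, by (10) for $\eta$. So $\psi_e(0)$ and $\psi_e'(0)$ are $O(\varepsilon)$. Both are Lipschitz in $e$ by (7) and (9), so this holds for all $e\in\eta$.

Now $\psi_e$ is twice the mixed difference of $\phi_\eta$ over the rectangle with corners $e,e'$. Hence $\phi_\eta=O(\varepsilon)$. By (10), all mixed differences of $txy+\frac12(V_\eta^++V_\eta^-)$ on $\eta$ are also $O(\varepsilon)$.

Thus both $K_\eta^\pm$ have the cross ratios of $k$ up to $O(\varepsilon)$. The configurations $\eta$ and $\omega$ differ in at most $L$ points on each side. By (S3), at the points of $\eta$,
$$np_\eta=k\circ k+O(\varepsilon),\qquad V_\eta^\pm=V[k]+O(\varepsilon).$$
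These points include the marked ones. By Step 2 and (9), $V[k]$ varies by $O(\varepsilon)$ over distance $\varepsilon$. Therefore $\|\Pi(t\,a\otimes b+V[k])\|=O(\varepsilon)$.

By Lemma 7, an equilibrium $k^*$ for $(\omega,t)$ exists within $O(\varepsilon)$ of $k$. By Lemma 5 it does not depend on the outcome of the walk. So $Np_\eta(e_0)=\pi^*(e_0)+O(\varepsilon)$ on the event (14).

**Step 4: return to $\omega$.** Up to a constant, $\log p_\eta(e_0)=\ell_{e_0}+\ell_{-e_0}$. By (13) and (9),
$$\log Np_\omega(e_0)\ge\mathbb E\log Np_\eta(e_0)-o(1)\ge\log\pi^*(e_0)-O(\varepsilon).$$
Since $e_0$ and $\varepsilon$ were arbitrary, $\pi\ge\pi^*-o(1)$ entrywise. This is uniform for $0<t\le T_3$, for any fixed $T_3\in(T_2,T_1)$.

Call a matrix *negligible* if the mean absolute value along each row and each column is uniformly $o(1)$. The matrices $\pi$ and $\pi^*$ have the same row and column means. So the one-sided bound shows that $\pi-\pi^*$ is negligible.

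**Step 5: entrywise convergence.** By Lemmas 5 and 7, $k^*$ varies by $o(1)$ on bounded $\sigma$-intervals. Since $\partial_\sigma^2\pi$ is bounded, $\partial_\sigma\pi$ is negligible. By (10),
$$\partial_\sigma\pi_{ij}=-2\big\langle\sqrt{\pi_{ij}\pi_{ij'}\pi_{i'j}\pi_{i'j'}}\,\sinh(\phi_{ij}-\phi_{ij'}-\phi_{i'j}+\phi_{i'j'})\big\rangle_{i',j'}.$$
Multiply by $\phi_{ij}$ and average over $i,j$. Symmetrizing gives $\langle\phi_{ij}^2\rangle=o(1)$.

Next fix $i$ and average only over $j$. The terms $\phi_{i'j}$ and $\phi_{i'j'}$ can now be dropped at a cost of $o(1)$. Symmetrizing in $j,j'$ gives $\langle\phi_{ij}^2\rangle_j=o(1)$. The same holds for columns, so $k^\pm-k^*$ is negligible.

Consequently $k^\pm(k^\mp)^Tk^\pm=k^*k^{*T}k^*+o(1)$ entrywise. That is, $V^\pm=V[k^*]\circ k^*/k^\pm+o(1)$. The row and column means of $V^\pm-V[k^*]$ are $o(1)$, so (10) reduces to
$$\partial_\sigma k^\pm_{ij}=\mp V[k^*]_{ij}\,(k^\pm_{ij}-k^*_{ij})+o(1),$$
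with $k^*$ frozen at $\sigma=0$. Here $V[k^*]\ge c$, and $k^\pm$ is bounded by (9). Integrate the $+$ equation from $\sigma=-S$ and the $-$ equation from $\sigma=S$. This gives $\|k^\pm-k^*\|\le Ce^{-cS}+o(1)$ at $\sigma=0$, for every fixed $S$. ∎

## 6. Proof of Theorem 1

We may assume that the spectra are simple. A small perturbation preserves (a)–(c), after halving $c_0$ in the statement. Parts 1 and 2 then pass to the limit by the theorems of Hurwitz and Vitali.

**Analytic continuation.** Fix $t_0\in[0,T]$, and let $\mathcal A$ be the derivative of $\mathcal F_{t_0}$ at $z^*(t_0)$. For $t_0=0$ take $z^*=(1,0)$. There $Q_\pm$ are the identity on $\mathcal H$, so the conclusion of Lemma 6 still holds.

By Lemma 6 and the holomorphic functional calculus, the stable and unstable projections $P_-,P_+$ of $\mathcal A$ satisfy
$$\|e^{\zeta\mathcal A}P_\mp\|\le Ce^{-c|\zeta|}\qquad\text{for }|\operatorname{Im}\zeta|\le\pm c\operatorname{Re}\zeta.$$
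Put $\zeta=\log t$ and $w=z-z^*(t_0)$. Then (10) reads $w'=N(\mathcal Aw+\mathcal G(\zeta,w))$. On $\|w\|\le\delta$, the remainder $\mathcal G$ is bounded by $C(|t-t_0|+\delta^2)$ and is $C\delta$-Lipschitz in $w$.

Choose $\delta$ small and then $\delta'\ll\delta$. Take a rhombus with real vertices $\zeta_-<\zeta_+$ and sides of slope $\pm c$, on which $|e^\zeta-t_0|\le\delta'$. On its real diagonal $\|w\|\le C\delta'$ for large $N$. For $t_0>0$ this follows from Proposition 8 and Lemmas 5 and 7. For $t_0=0$ it follows from (9) and (S2).

On that diagonal,
$$w(\zeta)=\sum_\pm\Big[e^{N(\zeta-\zeta_\pm)\mathcal A}P_\pm w(\zeta_\pm)+N\int_{\zeta_\pm}^\zeta e^{N(\zeta-\zeta')\mathcal A}P_\pm\,\mathcal G(\zeta',w(\zeta'))\,d\zeta'\Big].$$
Keep the data $P_\pm w(\zeta_\pm)$ fixed and integrate along straight segments. The right side is then a contraction on the ball of radius $\delta$ in the bounded holomorphic functions on the rhombus. It is also a contraction on the corresponding ball of continuous functions on the diagonal. So the true state extends to the rhombus, with $\|w\|\le\delta$.

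For $t_0>0$ this gives a disc about $t_0$ of radius $c't_0$. For $t_0=0$ take $\zeta_+=\log\delta'$ and let $\zeta_-\to-\infty$. The rhombi then cover a half-strip $\operatorname{Re}\zeta<-C$, $|\operatorname{Im}\zeta|<2\pi$. Since $I_n(0)=1$ for all $n$, the state is holomorphic in $t$ near $0$. The extension is therefore $2\pi i$-periodic, and it descends to a disc of fixed radius about $t=0$.

Thus $z$ is bounded and holomorphic on a fixed neighbourhood of $[0,T]$. By (5),
$$\big(t\,(\log I_N)'\big)'=N^2\langle a_ib_j\pi_{ij}\rangle.\tag{15}$$
A zero of $I_N$ would give the left side a double pole. This proves part 1.

**The expansion.** On a disc of fixed radius about $t_0$, the map $\mathcal F_t$ has a holomorphic, uniformly Lipschitz local inverse $\Psi_t$. By (10), $z=\Psi_t(N^{-1}\theta z)$. For $m\ge1$ and a complex parameter $\hbar$, define
$$z^{(0)}=\Psi_t(0),\qquad z^{(j+1)}=\Psi_t(\hbar\,\theta z^{(j)})\quad(j<m).$$
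Shrink the radius of the disc by $c/m$ at each step. By Cauchy's estimate, the iterates are bounded and holomorphic for $|\hbar|\le c''/m$. If $1/N$ lies in this range, then $\|z-z^{(m)}\|\le(Cm/N)^m$ at $\hbar=1/N$.

Since $z^{(j+1)}-z^{(j)}=O(\hbar^{j+1})$, the coefficient $z_j$ of $\hbar^j$ in $z^{(m)}$ does not depend on $m\ge j$. Cauchy's estimate in $\hbar$ gives
$$\|z_j\|\le C(Cj)^j,\qquad\Big\|z-\sum_{j<m}N^{-j}z_j\Big\|\le(Cm/N)^m.$$
When $m\ge c''N/2$, the second bound follows from the first.

We have $z_0=z^*$ for real $t>0$, and $z_0$ determines the other $z_j$ recursively. So the $z_j$ from different discs agree on a fixed convex neighbourhood $\Omega$ of $[0,T]$. Integrating (15) twice from $0$ gives
$$N^{-2}\log I_N=\sum_{j<m}N^{-j}E_j(t)+O\big((Cm/N)^m\big),\tag{16}$$
with $E_j$ holomorphic on $\Omega$ and $|E_j|\le C(Cj)^j$.

**Identification of the coefficients.** The construction near $t_0=0$ uses only case (a) of Proposition 4. So it applies to all spectra, including those with repeated eigenvalues. Replace each eigenvalue by $n$ copies. This only repeats rows and columns in the recursion, so it changes neither $E_j$ nor the empirical measures.

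Let $n\to\infty$ and compare Taylor coefficients in (16) and (1). We obtain $E_{2g}=F_g$ and $E_{2g+1}=0$. Taking $m=2G$ proves part 2. Part 3 follows from $z_0=z^*$, equation (15) and Lemma 5. ∎

## 7. Proof of Theorem 2

**Part 1.** For rank-one projections,
$$I_N(t)=(N-1)\int_0^1e^{Ntw}(1-w)^{N-2}\,dw.$$
So $N^{-1}\log I_N$ tends to $0$ on $[0,1]$ and to $t-1-\log t$ on $[1,\infty)$. Suppose that infinitely many $I_N$ had no zeros in some disc about $1$. Since $N^{-1}\log|I_N|\le|t|$, Montel's theorem would make the limit analytic at $1$. It is not.

**Part 2: no common gap level.** Normalize both supports to have convex hull $[0,1]$. Let $a,b$ be the quantile functions, and take $a_i=a((i-\frac12)/N)$ and $b_j=b((j-\frac12)/N)$.

Each quantile function is the sum of finitely many jumps and an absolutely continuous part. The derivative of the latter is in $L^2$, because $\int a'^2=\int dx/f$. An admissible $q$ has $\ell^2$ operator norm at most $1$. By Cauchy–Schwarz, the absolutely continuous parts contribute at most $\|a'\|_2\|b'\|_2$ to $\Gamma$.

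Suppose the $i$th gap contains a jump of $a$. Its level is not a gap level of $\nu$, so $b$ is Lipschitz near that level. Hence $\beta_j\le C/N$ for $|i-j|\le cN$, while $q_{ij}\le C/N$ for the other $j$. Thus $N\sum_j\beta_jq_{ij}\le C$. Jumps of $b$ are treated in the same way.

So $\Gamma$ is bounded. By case (c) of Theorem 1 and Vitali's theorem, $F$ is analytic on $[0,\infty)$.

**Part 2: a common gap level.** Cut both measures at all their common gap levels. This gives $k\ge2$ pairs of blocks, of masses $m_1,\dots,m_k$. After normalization, each pair is regular and has no common gap level. So its free energy $F^{(l)}$ is analytic on $[0,\infty)$.

Discretize block $l$ by $N_l=m_lN+O(1)$ quantiles, with $\sum N_l=N$. Let $D=\det(e^{Nta_ib_j})$, and let $D_l$ be the determinant of the $l$th diagonal block.

Consider $k$ independent families of nonintersecting Brownian bridges on the time interval $[0,1]$, with variance parameter $1/(Nt)$. Family $l$ joins the $l$th block of $A$ to the $l$th block of $B$. By the Karlin–McGregor formula, $D/\prod D_l$ is the probability that different families do not meet.

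By Dyson's description of Hermitian Brownian motion, conditioned on its final spectrum, family $l$ is the eigenvalue process of
$$(1-r)A_l+r\,UB_lU^*+W(r),\qquad 0\le r\le1.$$
Here $U$ is a random unitary and $W$ is a Hermitian Brownian bridge. With probability at least $1/2$, the operator norm of $W(r)$ is at most $C/\sqrt t$ for all $r$. This follows from Doob's inequality and the standard bound on the norm of a GUE matrix.

Consecutive blocks are a fixed distance apart at both ends. So Weyl's inequality gives $2^{-k}\le D/\prod D_l\le1$ for all sufficiently large $t$, uniformly in $N$. The HCIZ formula now yields, for large $t$,
$$F(t)=\sum_lm_l^2F^{(l)}(t/m_l)-\tfrac12\Big(1-\sum_lm_l^2\Big)\log t+\mathrm{const}.$$
If $F$ were analytic on $(0,\infty)$, this identity would hold for all $t>0$. As $t\to0$ its right side diverges, whereas $0\le F(t)\le t$. Hence $F$ has a singularity in $(0,\infty)$. ∎
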